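# An invariance principle for minimum spanning trees of inhomogeneous random graphs of arbitrary rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Give each pair $\{x,y\}$ of $n$ vertices an independent exponential capacity of rate $a_{xy}$. We find the scaling limit of the minimum spanning tree for square integrable rate matrices with a spectral gap, under regularity conditions that allow any rank and any power law exponent $\tau>3$. The limit depends on the matrix only through its unit Perron eigenvector $\varphi$. With distances multiplied by $\|\varphi\|_3^2$, the tree converges in the Gromov–Hausdorff–Prokhorov sense to a compact random tree whose law is determined by the limits of the largest coordinates of $\varphi/\|\varphi\|_3$. The limit is that of the complete graph if and only if $\|\varphi\|_\infty=o(\|\varphi\|_3)$. In rank 1, this answers Safsafi's question for weights with a finite third moment. For power law weights it gives the mass measure and the typical distances, which Bhamidi and Sen left open.

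***Index terms—*** Minimum spanning tree, inhomogeneous random graphs, scaling limit, universality

## 1 Introduction

### 1.1 The model

Let $V=\{1,\dots,n\}$ and let $A=(a_{xy})$ be a symmetric irreducible matrix with nonnegative entries. Between distinct vertices $x$ and $y$, edges arrive at the times of an independent Poisson process of rate $a_{xy}$. The arrival time of an edge is its *capacity*, and $G_t$ is the multigraph of edges of capacity at most $t$.

The minimum spanning tree consists of the edges that join two different components when they arrive. Only the first edge of each pair matters, so this is the minimum spanning tree for independent exponential capacities. The rank-1 model is the case $a_{xy}=w_xw_y$.

Multiplying $A$ by a constant only changes the unit of time, so we always take its largest eigenvalue to be $1$. Define $\varphi>0$ and $\sigma$ by
$$A\varphi=\varphi,\qquad \sum_x\varphi_x^2=1,\qquad \sigma=\Big(\sum_x\varphi_x^3\Big)^{1/3},$$
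and label the vertices so that $\varphi_1\ge\varphi_2\ge\cdots$.

Fix $\bar t_n\in(1,\infty]$ with $\liminf\bar t_n>1$. Let $T_n$ be the minimum spanning tree of the component of $G_{\bar t_n}$ with the most vertices. For $\bar t_n=\infty$ this is the whole tree. We write $d$ for the tree distance, and $rT_n$ for the space $(T_n,rd)$ with its uniform probability measure. Convergence of such spaces is in law for the Gromov–Hausdorff–Prokhorov (GHP) topology.

### 1.2 Definition of the exploration process

We explore $G_t$, for fixed $t$, by a threshold construction in the style of Sellke [19] and Limic [16]. Let $(\xi_x)$ be independent exponential variables of mean $1$. The state is a number $h\ge0$ and a vector $u\in[0,1]^V$, both initially zero. Put
$$s=h\varphi+tAu,\qquad D=\{x:\xi_x\le s_x\}.$$
The vertices of $D$ are *discovered*. The process runs as follows until $u\equiv1$.

- If some $y\in D$ has $u_y<1$, we increase $u_y$ at unit speed for the earliest discovered such $y$.
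- Otherwise $u=1_D$. The process is then *idle*, and we increase $h$ at unit speed.

While $u_y$ goes from $0$ to $1$, each undiscovered $x$ is discovered independently with probability $1-e^{-ta_{xy}}$. The sets discovered between idle periods therefore have the joint law of the components of $G_t$.

The processes $m_x=1_{x\in D}-\xi_x\wedge s_x$ are orthogonal martingales with quadratic variations $1_{x\in D}$. With $\omega_x=(s_x-\xi_x)_+$, which vanishes outside $D$, we have
$$1_D=s-\omega+m.\tag{1}$$

### 1.3 Conditions and main theorems

The matrix depends on $n$, which may run through any infinite set of integers. Let $X$ be a uniform vertex, and put
$$b_x=\sum_ya_{xy}^2,\qquad d_x=\sum_ya_{xy},\qquad \psi(v)=\sum_x\varphi_x^2\min(1,v\varphi_x).$$

**Conditions 1.** There is $\gamma\in(0,1)$ such that, for large $n$:

1. The variables $nb_X$ are uniformly integrable.
2. The second largest eigenvalue of $A$ is at most $1-\gamma$.
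3. The variables $1/(\sqrt n\varphi_X)$ are tight.
4. $\psi(w)\ge\gamma(w/v)^\gamma\psi(v)$ for $0<v\le w\le\sqrt n$.
5. $\sum_{y\notin S}a_{xy}\ge\gamma d_x$ for all $x$ and all $S$ with $|S|\le\gamma n$.

We refer to these as (i)–(v) and assume them throughout. Condition (i) is a finite variance assumption. Conditions (ii) and (iii) express irreducibility in the limit. Condition (iv) is a one-sided regularity condition on the tail of $\varphi$, and is automatic when $\sqrt n\varphi_X$ has a bounded third moment. Condition (v) prevents a few exceptional vertices from forming a long path.

Let $\mathscr M$ be the limit of $n^{-1/3}T_n$ for the complete graph with i.i.d. capacities, constructed by Addario-Berry, Broutin, Goldschmidt and Miermont [1].

**Theorem 1 (Invariance principle).** *Suppose that $\varphi_i/\sigma\to\theta_i$ for every $i\ge1$. Then*
$$\sigma^2T_n\longrightarrow\mathscr M^\theta,$$
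*where $\mathscr M^\theta$ is a compact random real tree with a non-atomic probability measure. Its law depends only on $\theta=(\theta_i)$.*

Since $\varphi_i\le\sigma$, the hypothesis always holds along subsequences. So under Conditions 1 alone, the diameter and the distance between two uniform vertices are of exact order $\sigma^{-2}$ in probability.

**Theorem 2 (The Gaussian class).** *We have $\mathscr M^0=\mathscr M$ in law. For $\theta\neq0$, the law of $\mathscr M^\theta$ is singular with respect to that of every multiple of $\mathscr M$. Consequently $\sigma^2T_n\to\mathscr M$ if and only if $\varphi_1=o(\sigma)$.*

**Corollary 3 (Examples).**

*(a) Let $a_{xy}\propto w_xw_y$, where $w_X\to W>0$ in law and $\mathbb E[w_X^3]\to\mathbb E[W^3]<\infty$. Then*
$$n^{-1/3}T_n\longrightarrow\frac{\mathbb E[W^2]}{\mathbb E[W^3]^{2/3}}\,\mathscr M .$$

*(b) Let $3<\tau\le4$ and $w_x\asymp(n/x)^{1/(\tau-1)}$. Let $a_{xy}\propto w_x+w_y$, or $a_{xy}\propto w_xw_yh_{xy}$ for an arbitrary symmetric array $h_{xy}\asymp1$. Then Conditions 1 hold. If $\tau<4$, then $\sigma^{-2}\asymp n^{(\tau-3)/(\tau-1)}$ and every limit has $\theta\ne0$. If $\tau=4$, then $\sigma^{-2}\asymp n^{1/3}(\log n)^{-2/3}$ and $\sigma^2T_n\to\mathscr M$.*

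*(c) Suppose that (v) holds and that the step functions with values $na_{xy}$ converge in $L^3([0,1]^2)$ to an irreducible kernel. Let $f$ be its leading eigenfunction, with $\|f\|_2=1$. Then $n^{-1/3}T_n\to\|f\|_3^{-2}\mathscr M$.*

*(d) Let $\bar t_n$ be bounded. Take a graph with independent edges of probabilities $\bar t_na_{xy}+O(a_{xy}^2)$, and give its edges i.i.d. continuous capacities. All the above conclusions hold for the minimum spanning tree of its largest component.*

**Notation.** We write $f(S)=\sum_{x\in S}f_x$, so that $\varphi^2(S)=\sum_{x\in S}\varphi_x^2$, and call $\varphi(S)$ the *weight* of $S$. We put $A(S,S')=\langle1_S,A1_{S'}\rangle$, and $A_U$ is the restriction of $A$ to $U$. Unmarked norms are Euclidean or operator norms, and
$$\Pi=I-\varphi\varphi^T,\qquad B=A\Pi=A-\varphi\varphi^T .$$
Constants $C,c>0$ do not depend on $n$, which is always large. Paths are self-avoiding. We count subgraphs with the Mecke formula, and bound edge-disjoint occurrences with the BK inequality [8].

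### 1.4 Motivation and previous work

Simulations [12] predict that distances in the minimum spanning tree of a network with degree exponent $\tau$ scale as $n^{1/3}$ for $\tau>4$ and as $n^{(\tau-3)/(\tau-1)}$ for $3<\tau<4$. This is expected to hold whatever the details of the model. For the complete graph, the diameter was found in [2] and the scaling limit in [1]. Addario-Berry and Sen [3] obtained a multiple of $\mathscr M$ for the random 3-regular graph, and indicated that their approach should adapt to inhomogeneous graphs.

Safsafi [17] proved bounds on the barely supercritical rank-1 graph with a finite third moment. That paper asks whether the minimum spanning tree converges to a multiple of $\mathscr M$, and expects a singular limit for heavier tails. Its sequel [18] proves that distances have order $n^{1/3}$ under a fourth moment assumption. Corollary 3(a) answers the question. Corollary 3(b) confirms the expectation for $3<\tau<4$ and shows that $\tau=4$ is still Gaussian.

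For rank 1 and $3<\tau<4$, Bhamidi and Sen [9] proved Gromov–Hausdorff convergence to a tree with points of infinite degree. They left open GHP convergence, typical distances, and the universality of their limits. Theorem 1 gives all three for the models satisfying Conditions 1. Their assumptions also allow a positive fraction of vanishing weights, which (iii) excludes.

For the general kernels of [11], the closest results concern critical components. Baslingker, Bhamidi, Broutin, Sen and Wang [7] treat $L^3$ graphons, and Clancy [14] treats component sizes in rank 2.

In rank 1, weights evolve exactly as a multiplicative coalescent, and the share of the giant component attached to a given set is a martingale. Both facts fail in higher rank. Our main substitute is that a *nonnegative* solution of $y\le f+tAy$ is nearly parallel to $\varphi$. Upper bounds on connection probabilities then give the cancellations we need, at every scale beyond the critical window.

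Several ideas come from earlier work. Following the giant component along a geometric sequence of times is from [2], and the urn approach to mass is from [1]. Tree diagrams are from [4]. Contracting subcritical components is from [7], and comparing their merging rates in Frobenius norm is from [10]. We read distances off the history of the mergers, in a spirit close to [13].

We do not treat $\tau\le3$ or matrices without a spectral gap.

## 2 Bounding connection probabilities

### 2.1 Spectral estimates

By (i), $\|A\|_{HS}^2=b(V)\le C$ and $\max b_x\to0$. Also $\varphi_x^2\le b_x$.

The function $\psi$ is concave, and $\psi(v)\le v\sigma^3$ with equality for $v\le1/\sigma$. Vertices with $\varphi_x\ge1/(2\sqrt n)$ carry at least $3/4$ of $\varphi^2$, so $\psi(\sqrt n)\ge3/8$. Hölder's inequality and (iv) give $n^{-1/6}\le\sigma\le Cn^{-c}$.

From now on $\sigma^2\le\varepsilon\le\bar\varepsilon$, where $\bar\varepsilon$ is a sufficiently small constant with $1+2\bar\varepsilon<\liminf\bar t_n$. Write $\varepsilon=\lambda\sigma^2$ and define $v_\varepsilon$ by $\psi(v_\varepsilon)=\varepsilon$. The remarks above and (iv) give
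$$\frac\lambda\sigma\le v_\varepsilon\le\frac{C\lambda^{1/\gamma}}\sigma,\qquad c\varepsilon^{1/\gamma}\sqrt n\le v_\varepsilon\le C\varepsilon\sqrt n,\qquad \varepsilon v_\varepsilon^2\ge\lambda^3.\tag{2}$$
By (iii) and (i), for every $\beta>0$ there is $\kappa>0$ such that
$$\varphi(S)\le\kappa\sqrt n\ \text{ or }\ \varphi^2(S)\le\kappa\quad\Longrightarrow\quad|S|\le\beta n\ \text{ and }\ b(S)\le\beta^2.\tag{3}$$
In that case $\|Bf\|\le\|Af\|\le\beta\|f\|$ for $f$ supported on $S$. Finally, (ii) gives, for $0\le t\le1+2\varepsilon$,
$$\langle f,(I-tA)f\rangle\ge\tfrac\gamma2\|\Pi f\|^2-2\varepsilon\langle\varphi,f\rangle^2,\qquad\|(I-tB)^{-1}\|\le2/\gamma.\tag{4}$$

Using (iv), fix $L\ge2$ such that $\psi(w/L)\le\psi(w/2)/4$ for all $w\le2\sqrt n$. Put $c_0=1/(20L)$. We call $(U,t)$ *$\varepsilon$-subcritical* if $t\le1+2\varepsilon$ and $t\|A_U\|\le1-c_0\varepsilon$.

**Lemma 4.** *If $\varphi^2(S)\ge(1+4c_0)\varepsilon$ and $t\le1+(1+c_0)\varepsilon$, then $(V\setminus S,t)$ is $\varepsilon$-subcritical.*

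*Proof.* As $\varphi_x^2\le\varepsilon$, we may shrink $S$ so that $\kappa=\varphi^2(S)\le3\varepsilon$. Let $f$ be a unit vector vanishing on $S$. Put $a=\langle\varphi,f\rangle$ and
$$E=\langle f,(I-A)f\rangle=\langle\Pi f,(I-B)\Pi f\rangle.$$
For $u=\varphi1_S$ we have $\langle\Pi f,u\rangle=-a\kappa$. By Cauchy–Schwarz and (3),
$$a^2\kappa^2\le E\,\langle u,(I-B)^{-1}u\rangle\le E\kappa(1+\beta/\gamma),$$
where $\beta\to0$ as $\bar\varepsilon\to0$. Also $a^2\ge1-E/\gamma$ by (ii). Hence $E\ge(1+3c_0)\varepsilon$, which gives $\|A_{V\setminus S}\|\le1-(1+3c_0)\varepsilon$. ∎

**Lemma 5.** *Let $(U,t)$ be $\varepsilon$-subcritical. Let $\chi(x,y)$ be the probability that $x$ and $y$ are connected in $G_t[U]$, extended by zero outside $U$. Then*
$$\|\chi\|\le C/\varepsilon,\qquad\|\Pi\chi\|=\|\chi\Pi\|\le C/\sqrt\varepsilon .$$
*With sums over the components of $G_t[U]$,*
$$\mathbb E\sum_{\mathcal C}\varphi^2(\mathcal C)^2\le C\sigma^4,\qquad\mathbb E\sum_{\mathcal C}\|A1_{\mathcal C}\|^2\le\frac C\varepsilon,\qquad\mathbb E\sum_{\mathcal C}\|B1_{\mathcal C}\|^2\le\frac C{\sqrt\varepsilon}.$$

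*Proof.* Entrywise, $\chi\le\sum_k(tA_U)^k$, which gives the first bound.

Let $f\ge0$, $y=\chi f$ and $Q=\langle f,y\rangle$. Splitting a path at its first edge gives $0\le y\le f+tAy$, so $\langle y,(I-tA)y\rangle\le Q$. Since $y$ is supported on $U$, this yields $c_0\varepsilon\|y\|^2\le Q$. Then (4) yields
$$\|\Pi y\|^2\le CQ\le C\|f\|^2/\varepsilon.$$
Splitting a general $f$ into positive and negative parts proves the second bound.

Moreover
$$Q\le\langle f,\varphi\rangle\|y\|+\|f\|\|\Pi y\|\le C\sqrt Q\,\big(\langle f,\varphi\rangle/\sqrt\varepsilon+\|f\|\big).$$
For $f=\varphi^2$ this gives $Q\le C\sigma^4$. The last two expectations equal $\operatorname{tr}(A\chi A)$ and $\operatorname{tr}(A\Pi\chi\Pi A)$, and $\|A\|_{HS}\le C$. ∎

### 2.2 Long paths

**Lemma 6.** *Let $t\le1+2\varepsilon$, and let $q_\ell(x)$ be the probability that a path of length $\ell$ starts at $x$ in $G_t$. There is an integer $\ell_\varepsilon\asymp1/\varepsilon$ such that $\|q_{\ell_\varepsilon}\|\le Cv_\varepsilon$.*

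*Proof.* We first show that every vector $q\ge0$ with norm $r$ satisfies
$$\|q\|_3^3+\|\Pi q\|^2\ge cr^2\psi(r).\tag{5}$$
Let $a=\langle\varphi,q\rangle$. If $a\le r/2$, the second term suffices. Otherwise, each $x$ has $q_x\ge a\varphi_x/2$ or $|(\Pi q)_x|\ge a\varphi_x/2$, so the left side is at least $a^2\psi(a)/8$.

Conditioning on $G_t-x$ and using Jensen's inequality gives $q_{\ell+1}\le1-e^{-tAq_\ell}$. Thus $q_{\ell+1}+q_{\ell+1}^2/2\le tAq_\ell$. Take the inner product with $q_{\ell+1}\le q_\ell$ and use (4). With $r_\ell=\|q_\ell\|$, we get
$$r_{\ell+1}^2+\tfrac12\|q_{\ell+1}\|_3^3+\tfrac\gamma2\|\Pi q_\ell\|^2\le(1+2\varepsilon)r_\ell^2 .$$
Two consecutive instances, together with (5) for $q_{\ell+1}$, give
$$r_{\ell+2}^2\big(1+c\psi(r_{\ell+2})\big)\le(1+2\varepsilon)^2r_\ell^2 .$$
By (iv) there is $v'\in[v_\varepsilon,Cv_\varepsilon]$ with $c\psi(v')\ge10\varepsilon$. For $w\ge v'$, the decreasing sequence $(r_\ell)$ therefore spends at most $C/\psi(w)$ steps in $[w,2w]$. As $r_0=\sqrt n$, it falls below $v'$ within
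$$\sum_{j\ge0:\,2^jv'\le\sqrt n}\frac C{\psi(2^jv')}\le\frac C\varepsilon$$
steps, by (iv) again. ∎

**Lemma 7.** *(a) For $t\le1+2\varepsilon$, the components of $G_t$ satisfy $\mathbb E\sum_{\mathcal C}\|A1_{\mathcal C}\|^2\le Cv_\varepsilon^2$.*

*(b) If $(U,t)$ is $\varepsilon$-subcritical, then $G_t[U]$ contains a path longer than $C\varepsilon^{-1}\log(2\lambda)$ with probability at most $C\lambda^{-2}$.*

*Proof.* Put $\ell=\ell_\varepsilon$ and $q=q_\ell$. By the BK inequality, the matrix of connection probabilities in $G_t$ is entrywise at most $\sum_{j<2\ell}(tA)^j+qq^T$. The expectation in (a) is thus at most $C\ell+\|q\|^2\le Cv_\varepsilon^2$.

A path of length $k+3\ell$ has at least $\ell$ subpaths of length $k$ that extend by disjoint paths of length $\ell$ at both ends. The expected number of such extendable paths in $G_t[U]$ is at most $\langle q,(tA_U)^kq\rangle$. So a path of length $k+3\ell$ exists with probability at most $C\varepsilon v_\varepsilon^2e^{-c_0\varepsilon k}$. Now use (2). ∎

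We will often use that $\varphi(S)=\langle\varphi,A1_S\rangle\le\|A1_S\|$.

## 3 Bounds on the exploration process

Call $S$ *$\varepsilon$-heavy* if $\varphi^2(S)\ge(1+4c_0)\varepsilon$ and $\varphi(S)\ge c_1v_\varepsilon$. The constant $c_1>0$ is fixed in the next proof.

**Theorem 8.** *With probability at least $1-C\lambda^{-2}$, the graph $G_{1+\varepsilon}$ has an $\varepsilon$-heavy component.*

*Proof.* Run the exploration with $t=1+\varepsilon$, and write
$$v=v_\varepsilon,\qquad g=\varphi(D),\qquad\kappa=\varphi^2(D),\qquad e=B1_D,\qquad w=h+tg .$$
Stop when $\kappa\ge(1+5c_0)\varepsilon$ for the first time. Up to and including that time, $\kappa\le3\varepsilon$. We choose a small constant $a$, then a much smaller $\eta$, and then $\bar\varepsilon$.

Let $K(z)=\sum_x\varphi_x^21\{\xi_x\le z\varphi_x\}$, so that $\psi/2\le\mathbb EK\le\psi$. Symmetrization and Doob's inequality give
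$$\mathbb E\sup_z|K(z)-\mathbb EK(z)|^2\le16\sum_x\varphi_x^4\le16\sigma^4.$$
Up to the stopping time, Doob's inequality also gives $\mathbb E\sup\langle\varphi,m\rangle^2\le12\varepsilon$ and $\mathbb E\sup\|Bm\|^2\le C$. By (2), outside an event of probability $C_\eta\lambda^{-2}$ we have throughout
$$|\langle\varphi,m\rangle|\le\eta\varepsilon v,\qquad\|Bm\|\le\eta\sqrt\varepsilon\,v,\qquad\sup|K-\mathbb EK|\le\eta\varepsilon.\tag{6}$$
Assume (6).

*Step 1: at idle times, $w<av$ and $h\le4a\varepsilon v$.* At an idle time $s=w\varphi+te$. Applying $B$ to (1) gives $(I-tB)e=Bm-B\omega$. We have $\|\omega\|\le w\sqrt\kappa+2\|e\|$, and $\|B\omega\|\le\eta\|\omega\|$ by (3). Hence
$$\|e\|\le C\eta\sqrt\varepsilon\,(v+w).\tag{7}$$
The inner product of (1) with $\varphi$ now gives
$$h+\varepsilon g=\langle\varphi,\omega\rangle-\langle\varphi,m\rangle=w\kappa-\sum_{x\in D}\varphi_x\xi_x+O\big(\eta\varepsilon(v+w)\big).\tag{8}$$

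Suppose that $w\ge av$. A vertex $x\notin D$ with $\xi_x\le w\varphi_x/2$ has $t|e_x|\ge w\varphi_x/2$. So (7) gives $K(w/2)\le\kappa+O(\eta\varepsilon/a)$. In particular $w/2\le\sqrt n$, and the choice of $L$ gives $K(w/L)\le\kappa/2+O(\eta\varepsilon/a)$. Therefore
$$\sum_{x\in D}\varphi_x\xi_x\ge\frac wL\big(\kappa-K(w/L)\big)\ge\frac{w\kappa}{2L}-O(\eta\varepsilon w/a).$$
The left side of (8) is at least $\varepsilon w/t$. It follows that
$$\frac\varepsilon t\le\Big(1-\frac1{2L}\Big)\kappa+O(\eta\varepsilon/a).$$
This contradicts $\kappa<(1+\frac1{4L})\varepsilon$. So $w<av$, and (8) gives the bound on $h$. As $h$ is continuous and increases only at idle times, that bound holds up to the stopping time.

*Step 2: up to the stopping time, $g\le2av$ implies $\kappa\le c_0\varepsilon$.* Put $F=A1_D=g\varphi+e$. Since $\omega\ge0$ and $u\le1_D$, (1) gives $0\le F\le h\varphi+tAF+Am$. Taking the inner product with $F$ and using (4),
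$$\tfrac\gamma2\|e\|^2\le2\varepsilon g^2+hg+g|\langle\varphi,m\rangle|+\|e\|\|Bm\|.$$
So $\|e\|\le Ca\sqrt\varepsilon\,v$. Put $z=\sqrt a\,v\ge2w$. As $s\le w\varphi+te$, each $x\in D$ has $\xi_x\le z\varphi_x$ or $te_x\ge z\varphi_x/2$. By (iv),
$$\kappa\le K(z)+C\|e\|^2/z^2\le(Ca^{\gamma/2}+\eta+Ca)\varepsilon\le c_0\varepsilon .$$

In the last idle period we thus have $g<av$ and $\kappa\le c_0\varepsilon$. At the stopping time we have $\kappa\ge(1+5c_0)\varepsilon$, and hence $g>2av$. The vertices discovered in between lie in one component, which is heavy with $c_1=a$. ∎

## 4 The structure of the tree after the critical window

**Theorem 9.** *Let $\rho>0$. For every sufficiently large fixed $\lambda$ and all large $n$, the following hold with probability at least $1-\rho$.*

*(a) The graph $G_{1+\lambda\sigma^2}$ has a unique $\lambda\sigma^2$-heavy component $\mathcal G$. It lies in $T_n$, and the other components satisfy $\sum\varphi(\mathcal C)^2\le\rho\,\varphi(\mathcal G)^2$.*

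*(b) Every vertex of $T_n$ is within distance $\rho\sigma^{-2}$ of $\mathcal G$.*

*(c) Let $S\subset\mathcal G$ be chosen by a given, possibly randomized, rule from the tree on $\mathcal G$. Let $\hat S$ be the set of vertices of $T_n$ whose nearest point in $\mathcal G$ lies in $S$. Then*
$$\left|\frac{|\hat S|}{|T_n|}-\frac{\varphi(S)}{\varphi(\mathcal G)}\right|\le\rho .$$

*The thresholds for $\lambda$ and $n$ do not depend on the rule.*

The proof occupies this section. Limits in $n$ are taken with all other parameters fixed.

### 4.1 The distance to the giant component

Put $\lambda_j=(1+c_0)^j\lambda$, $\varepsilon_j=\lambda_j\sigma^2$, $t_j=1+\varepsilon_j$ and $v_j=v_{\varepsilon_j}$. Consider the indices with $\varepsilon_j\le\bar\varepsilon$. Let $N_j$ be the number of $\varepsilon_j$-heavy components of $G_{t_j}$.

For a fixed set $\Gamma$, the event that $\Gamma$ is a component of $G_{t_j}$ is independent of the edges inside $V\setminus\Gamma$. If $\Gamma$ is $\varepsilon_j$-heavy, then $(V\setminus\Gamma,t_{j+1})$ is $\varepsilon_j$-subcritical. Lemma 5 therefore gives $\mathbb E[N_j(N_j-1)]\le C\lambda_j^{-2}\,\mathbb EN_j$, so
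$$\mathbb EN_j\le C.\tag{9}$$

Apply Lemmas 5 and 7(b) to the complement of each heavy component, using (9), and combine with Theorem 8. Outside an event of probability $C\lambda^{-2}$, the following hold for all $j$:

- $G_{t_j}$ has an $\varepsilon_j$-heavy component $\mathcal G_j$.
- $G_{t_{j+1}}[V\setminus\mathcal G_j]$ has no component with $\varphi^2(\mathcal C)\ge\varepsilon_j$, and no path longer than $C\varepsilon_j^{-1}\log(2\lambda_j)$.
- The other components of $G_{t_0}$ satisfy $\sum\varphi(\mathcal C)^2\le\lambda^{-1}\varphi(\mathcal G_0)^2$.

The second property shows that $\mathcal G_j$ is unique and that $\mathcal G_j\subset\mathcal G_{j+1}$. It also bounds the length of the tree path from any vertex of $\mathcal G_{j+1}$ to $\mathcal G_j$. Summing over $j$, with $\mathcal G=\mathcal G_0$,
$$\max_j\max_{x\in\mathcal G_j}d(x,\mathcal G)\le C\sigma^{-2}\lambda^{-1}\log(2\lambda).\tag{10}$$
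By (2), the last $\mathcal G_j$ has at least $\varphi(\mathcal G_j)^2\ge cn$ vertices.

### 4.2 The weight attached to a subset

Fix a small $\varepsilon_*<\bar\varepsilon$, and let $J$ be the last index with $\varepsilon_J\le\varepsilon_*$.

By (9), it is enough to prove uniform estimates under the following conditioning. We fix an $\varepsilon_0$-heavy set $\Gamma$, and condition on its being a component of $G_{t_0}$, on the tree spanning it, and on $S\subset\Gamma$.

Let $\Gamma_t$ be the component of $G_t$ containing $\Gamma$, and let $S_t$ be the part of it whose tree path to $\Gamma$ ends in $S$. Put
$$g_t=\varphi(\Gamma_t),\qquad F_t=A1_{\Gamma_t},\qquad p_t=\frac{\varphi(S_t)}{g_t},\qquad Z_t=A1_{S_t}-p_tF_t .$$
Note that $Z_t\perp\varphi$. In rank 1, $Z_t$ would vanish.

Let $\zeta$ be the first $t\in[t_0,t_J]$ at which, for the index $j$ with $t_j\le t<t_{j+1}$, either $\Gamma_t$ is not $\varepsilon_j$-heavy or $\|F_t\|>\varepsilon_j^{-1/8}v_j$. Put $\zeta=\infty$ if there is no such time. By Section 4.1 and Lemma 7(a), the process started from $\mathcal G$ has $\zeta=\infty$ outside an event of probability $C(\lambda^{-2}+\varepsilon_*^{1/4})$.

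**Lemma 10.** *The probability that $\zeta=\infty$ and one of the bounds*
$$|p_{t_J}-p_{t_0}|\le\lambda^{-1/2}+\varepsilon_*^{1/4},\qquad\|Z_{t_J}\|\le n^{1/4},\qquad\|\Pi F_{t_{J-2}}\|\le\varepsilon_*^{1/4}g_{t_{J-2}}$$
*fails is at most $C(\lambda^{-1}+\varepsilon_*^{1/8})+o(1)$.*

*Proof.* We may assume $\zeta>t_0$. Stop all processes at $\zeta\wedge t_J$.

Given the history of $(\Gamma_t,S_t)$, the edges inside $V\setminus\Gamma_t$ are unconditioned. Let $\pi_t(\mathcal C)$ be the conditional probability that $\mathcal C$ is a component of $G_t[V\setminus\Gamma_t]$. The set $\mathcal C$ is absorbed into $S_t$ at rate $\pi_t(\mathcal C)A(\mathcal C,S_t)$, and into $\Gamma_t\setminus S_t$ at rate $\pi_t(\mathcal C)A(\mathcal C,\Gamma_t\setminus S_t)$. Put $i=1$ in the first case and $i=0$ in the second. Before $\zeta$, Lemma 5 applies to $\chi_t=\sum_{\mathcal C}\pi_t(\mathcal C)1_{\mathcal C}1_{\mathcal C}^T$.

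The sets absorbed during $(t_j,t_{j+1}]$ are disjoint, and each lies in a component of $G_{t_{j+1}}[V\setminus\Gamma_{t_j}]$. Since $A\ge0$, Lemma 5 gives
$$\mathbb E\sum_{\mathcal C\text{ absorbed in }(t_j,t_{j+1}]}\|A1_{\mathcal C}\|^2\le C/\varepsilon_j.\tag{11}$$

*The process $p$.* In terms of the values before a jump,
$$\Delta p=\frac{(i-p)\varphi(\mathcal C)}{g+\varphi(\mathcal C)}=\frac{(i-p)\varphi(\mathcal C)}g+O\Big(\frac{\varphi(\mathcal C)^2}{g^2}\Big).$$
The main terms have drift $\langle\varphi,\chi_tZ_t\rangle/g_t$. Since $Z_t\perp\varphi$ and $|Z_t|\le F_t$, its absolute value is at most
$$C\varepsilon_j^{-1/2}\|F_t\|/g_t\le C\varepsilon_j^{-5/8}.$$
The integrated drift is thus at most $C\varepsilon_*^{3/8}$. By (11) and (2), the variance of the martingale part and the expected sum of the error terms are at most $C\sum_j(\varepsilon_jv_j^2)^{-1}\le C\lambda^{-3}$. Markov's inequality gives the first bound.

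*The process $Z$.* Put $H=A-F\varphi^T/g$. Direct computation gives
$$\Delta Z=(i-p)\,\frac g{g+\varphi(\mathcal C)}\,H1_{\mathcal C}.$$
Here $\|H\|\le C\varepsilon_j^{-1/8}$ and $\|H1_{\mathcal C}\|\le C\varepsilon_j^{-1/8}\|A1_{\mathcal C}\|$. The main terms $(i-p)H1_{\mathcal C}$ have drift $H\chi_tZ_t$, of norm at most $C\varepsilon_j^{-5/8}\|Z_t\|$. By (11), their martingale part has variance at most $C\sum_j\varepsilon_j^{-5/4}$, and the remaining terms have expected total norm at most $C\sum_j\varepsilon_j^{-9/8}/v_j$. Also $\|Z_{t_0}\|=O(\sigma^{-5/4})$. Gronwall's inequality gives
$$\mathbb E\sup_t\|Z_t\|=O(\sigma^{-5/4})=o(n^{1/4}).$$

*The process $\Pi F$.* It has jumps $B1_{\mathcal C}$ and drift $B\chi_tF_t$, of norm at most $C\varepsilon_j^{-5/8}v_j$. Its initial value and its martingale part are $o(\sqrt n)$ in mean. Its expected norm at time $t_{J-2}\wedge\zeta$ is therefore at most $C\varepsilon_*^{3/8}v_{J-2}+o(\sqrt n)$. We conclude by (2) and Markov's inequality. ∎

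### 4.3 The supercritical phase

Here the constants $c_*,C_*$ may depend on $\varepsilon_*$. Condition on the history up to time $t_{J-2}$, and assume that $\Gamma_{t_{J-2}}$ is heavy and satisfies the third bound of Lemma 10. Put $\Gamma'=\Gamma_{t_{J-1}}$. We claim that with high probability
$$A(x,\Gamma')\ge c_*d_x\quad\text{for all }x.\tag{12}$$

At time $t_{J-2}$, the set $\{y:F_y<g\varphi_y/2\}$ has $\varphi^2$-mass at most $4\varepsilon_*^{1/2}$. By (2), (3) and (iii), if $\varepsilon_*$ is small then $F_y\ge c_*$ outside a set of at most $\gamma n/2$ vertices. Each such $y$ is either in $\Gamma_{t_{J-2}}$, or receives an edge to it by time $t_{J-1}$ with probability at least $c_*$, independently.

In row $x$ of $A$, discard the exceptional vertices and the $\lfloor\gamma n/2\rfloor$ largest entries. The remaining entries are at most $Cd_x/n$, and by (v) they sum to at least $\gamma d_x$. Hoeffding's inequality and a union bound prove (12).

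Now condition on the history up to $t_{J-1}$ and assume (12). Call the sets absorbed by $\Gamma_t$ after time $t_J$ *ponds*. They partition $V\setminus\Gamma_{t_J}$.

**Lemma 11.** *The expected number of ponds with at least $k$ vertices is at most $C_*ne^{-c_*k}$. For each $x$, the tree path from $x$ to $\Gamma_{t_J}$ meets more than $k$ ponds with probability at most $e^{-c_*k}$.*

*Proof.* Let $t\ge t_J$, and explore the component $\mathcal C_t(x)$ of $x\notin\Gamma'$ one vertex at a time. When $y$ is examined, its edges to $\Gamma'$ and its edges to other new vertices are independent Poisson numbers. Their means are respectively at least $c_*td_y$ and at most $td_y$. If we list these edges in random order, each leads to $\Gamma'$ with conditional probability at least $c_*$. Hence
$$\mathbb P(x\notin\Gamma_t,\ |\mathcal C_t(x)|\ge k)\le\min\big(e^{-c_*(k-1)},e^{-c_*td_x}\big).$$
A component $\mathcal C$ is absorbed at rate at most $\sum_{x\in\mathcal C}d_x$. Bound the minimum by the geometric mean, multiply by $d_x$, integrate in $t$ and sum over $x$. This proves the first claim.

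Given the ponds and their absorption times, the attaching edges are independent. Each is chosen, proportionally to its rate, among the pairs joining the pond to $\Gamma_{t-}$. By (12) it ends in $\Gamma'$ with probability at least $c_*$. This proves the second claim. ∎

With high probability, every vertex is therefore within $C_*\log^2n=o(\sigma^{-2})$ of $\Gamma_{t_J}$. Every component of $G_{\bar t_n}$ other than $\Gamma_{\bar t_n}$ lies in a pond, so $T_n$ spans $\Gamma_{\bar t_n}$. With Section 4.1, this proves parts (a) and (b) of Theorem 9. It also shows that $|T_n|\ge cn$, with $c$ independent of $\varepsilon_*$.

**Lemma 12.** *The variables $1/d_X$ are tight. If $W$ is any random set with $|W|=o_{\mathbb P}(n)$, then only $o_{\mathbb P}(n)$ vertices have a tree path to $\Gamma_{t_J}$ that meets $W\setminus\Gamma_{t_J}$.*

*Proof.* Let $f=\varphi1\{\varphi>K/\sqrt n\}$. Then $\varphi_x\le Kd_x/\sqrt n+(Af)_x$. By (i), $\|Af\|\le\|f\|$ is small for large $K$. The first claim follows from (iii).

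By the first claim, (12) and Lemma 11, all but an arbitrarily small expected fraction of the vertices are absorbed by a fixed time $t$, along a path meeting at most a fixed number of ponds. The sum of the squared pond sizes has expectation $O(n)$. So does the sum of the squared degrees in $G_t$, because $\sum_xd_x^2\le n$. By Cauchy–Schwarz, a set of size $o_{\mathbb P}(n)$ keeps this property when we add its neighbours in $G_t$, or the ponds that it meets. Iterating a fixed number of times proves the second claim. ∎

*Proof of Theorem 9(c).* Write $F,Z,p$ for the values at time $t_J$. Condition on the history up to $t_J$, on the ponds and their absorption times, and on the rest of the tree, except for the endpoints in $\Gamma_{t_J}$ of the attaching edges.

Let $n_y$ be the number of vertices of $T_n$ whose last vertex before reaching $\Gamma_{t_J}$ is $y$. Then
$$|\hat S\setminus\Gamma_{t_J}|=\sum_yn_yI_y,$$
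where the $I_y$ are independent Bernoulli variables with means $p+Z_y/F_y$.

Lemma 12 gives $\max_yn_y=o_{\mathbb P}(n)$, so the conditional variance is $o_{\mathbb P}(n^2)$. Since $\|Z\|\le n^{1/4}$ and $F_y\ge c_*d_y$, the set $\{y:|Z_y|>aF_y\}$ has size $o(n)$ for every $a>0$. By Lemma 12 again, it contributes $o_{\mathbb P}(n)$ to $\sum_yn_y$. Hence
$$\big||\hat S|-p|T_n|\big|\le|\Gamma_{t_J}|+o_{\mathbb P}(n).$$
On $\{\zeta=\infty\}$ we have $\varphi(\Gamma_{t_J})\le C\varepsilon_*^{7/8}\sqrt n$, so $|\Gamma_{t_J}|/n$ is small with $\varepsilon_*$, by (3). Taking $\varepsilon_*$ small and $\lambda$ large in Lemma 10 finishes the proof. ∎

## 5 The structure of the tree in the critical window

From now on $\varphi_i/\sigma\to\theta_i$ for each $i$. Since $\varphi_i\le\sigma i^{-1/3}$, we have $\sum_x(\varphi_x/\sigma)^k\to\sum_i\theta_i^k$ for $k\ge4$. For $u\ge1$, (iv) gives
$$\gamma u^\gamma\le\lim_n\frac{\psi(u/\sigma)}{\sigma^2}=\sum_i\theta_i^2\min(1,u\theta_i)+u\Big(1-\sum_i\theta_i^3\Big).$$
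So $\sum\theta_i^3<1$ or $\sum\theta_i^2=\infty$. For such $\theta$ we use the following result.

**Theorem** (Aldous and Limic [6, Proposition 7]). *Let $x^{(n)}$ be finite nonincreasing positive vectors, and put $s_k=\sum_ix_i^k$. Suppose that $s_2\to0$, $s_3/s_2^3\to1$ and $x_i/s_2\to\theta_i$. Join $i$ and $j$ independently with probability $1-e^{-qx_ix_j}$, where $q=1/s_2-\Lambda$ and $\Lambda$ is fixed. Then the ordered component masses converge in law in $\ell^2$ to an almost surely nonzero vector, whose law depends only on $(\theta,\Lambda)$.*

For $\Lambda>0$, the same holds when $q=1/s_2-\Lambda+o(1)$. Indeed, replace $(x,q)$ by $(rx,q/r^2)$, where $r^2=(1/s_2-q)/\Lambda\to1$.

### 5.1 The weights of the subcritical components

Let $\delta=\Lambda\sigma^2\le\bar\varepsilon$ with $\Lambda\ge1$. We call the components $\mathcal C_1,\mathcal C_2,\dots$ of $G_{1-\delta}$, listed by decreasing weight, *blocks*. Put
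$$x_i=\sigma\varphi(\mathcal C_i),\qquad M_{ij}=\sigma^2A(\mathcal C_i,\mathcal C_j),\qquad\Sigma_k=\sum_i\varphi(\mathcal C_i)^k.$$

**Lemma 13.** *We have $\mathbb E\Sigma_2^2\le C\delta^{-2}$. If $\Lambda\to\infty$, then for every $k\ge3$,*
$$\Sigma_2=\delta^{-1}+o_{\mathbb P}(\sigma^2\delta^{-2}),\qquad\Sigma_k=\delta^{-k}\Big(\sum_x\varphi_x^k+o_{\mathbb P}(\sigma^k)\Big).$$

*Proof.* Put $t=1-\delta$, $R=(I-tA)^{-1}$ and $R^\circ=R-I$. Then $R\varphi=\varphi/\delta$ and
$$R^\circ=\frac t\delta\varphi\varphi^T+Q,\qquad Q=tB(I-tB)^{-1},\qquad\|Q\|\le C,\qquad\sum_yQ_{xy}^2\le Cb_x .$$
At most $a^{-3}$ vertices have $\varphi_x>a\sigma$, and $\max b_x\to0$. Hence $\sum_x\varphi_xb_x=o(\sigma)$. Put $\Phi=\operatorname{diag}(\varphi)$ and $P=\Phi^{1/2}R^\circ\Phi^{1/2}$. When $\Lambda\to\infty$, Cauchy–Schwarz gives
$$\|Q\varphi^2\|=o(\sigma^2),\qquad\sum_x\varphi_x^2R^\circ_{xx}=o(\sigma^2),\qquad\|P\|_{HS}=o(\sigma).\tag{13}$$

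*Upper bounds.* Clearly $\mathbb E\Sigma_2\le\langle\varphi,R\varphi\rangle=1/\delta$. For $k\ge3$, connected vertices $z_1,\dots,z_k$ are joined by a minimal tree. Its shape has $k$ labelled leaves and internal nodes of degree at least $3$. Leaf edges represent possibly empty paths, and internal edges represent nonempty paths.

Give each tree the weight $\prod_i\varphi_{z_i}$. The expected total weight of the trees of a given shape is at most a sum over the positions of the internal nodes, with a factor $\varphi/\delta$ for each leaf and $R^\circ$ for each internal edge. For the star this is $\delta^{-k}\sum_x\varphi_x^k$. We claim that every other shape contributes $O(\sigma^k\delta^{-k})$, and $o(\sigma^k\delta^{-k})$ if $\Lambda\to\infty$.

Say that $f\ge0$ has *order* $j$ if $f\le C\sigma^{j-1}\varphi+r$ with $\|r\|\le C\sigma^j$. Then $\|f\|_p\le C\sigma^j$ for $3\le p\le\infty$. The vector $\varphi$ has order $1$. If $f$ is a product of at least two factors of total order $j$, Hölder's inequality gives $\|f\|\le C\sigma^j$ and $\langle\varphi,f\rangle\le C\sigma^{j+1}$. So $R^\circ f$ has order $j$.

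Root the shape at an internal node and sum from the leaves inwards. At the root there are at least three factors, so the sum is $O(\sigma^k)$. A shape other than the star has a non-root internal node whose children are all leaves. This node produces $R^\circ\varphi^j\le\sigma^{j-2}R^\circ\varphi^2$. By (13), this has order $j$ with a constant $o(1)$ when $\Lambda\to\infty$. The claim follows.

*Variances.* Let $k\ge2$, and suppose that two $k$-tuples are each connected. Either they are connected edge-disjointly, or all $2k$ vertices are joined by a minimal tree that is not a star. By the BK inequality and the claim, $\operatorname{Var}\Sigma_k=O(\sigma^{2k}\delta^{-2k})$, with $o$ in place of $O$ if $\Lambda\to\infty$. This also proves the first assertion of the lemma.

*Lower bounds.* A *bypass* of a star is a path joining two of its vertices and using none of its edges. A given tuple is joined by at most one star without a bypass. We start from the sum over all stars made of walks. We then subtract those in which two positions are occupied by the same vertex or are joined by a bypass. Together, these two possibilities cost a factor $R(u,v)$.

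Let $N(u,v)=R^\circ(u,v)R(u,v)$. The two positions lie on one leg or on two different legs, so for $k\ge3$,
$$\sum_x\varphi_x^k-\delta^k\,\mathbb E\Sigma_k\le k\langle R\varphi^{k-1},N\varphi\rangle+k^2\operatorname{tr}(\Phi^{k-2}R^\circ\Phi R\Phi R^\circ).$$
The same argument with paths gives $\delta-\delta^2\mathbb E\Sigma_2\le\langle\varphi,N\varphi\rangle$.

By (13), $\langle\varphi,N\varphi\rangle=\sum_x\varphi_x^2R^\circ_{xx}+\|P\|_{HS}^2=o(\sigma^2)$. The trace is at most $\sigma^{k-3}\operatorname{tr}(P(\Phi+P)P)=o(\sigma^k)$. Finally,
$$(N\varphi)_u\le\frac{\varphi_u^3}\delta+|Q_{uu}|\varphi_u+\frac{2\sigma^3\varphi_u^2}{\delta^2}+2\sum_vQ_{uv}^2\varphi_v,$$
so $\|N\varphi\|=O(\sigma)$. As $R\varphi^{k-1}\le\sigma^{k-3}(2\sigma\varphi+|Q\varphi^2|)$, we get $\langle R\varphi^{k-1},N\varphi\rangle=o(\sigma^k)$. ∎

**Lemma 14.** $\ \mathbb E\sum_{i\ne j}(M_{ij}-x_ix_j)^2\le C\sigma$.

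*Proof.* We have $M_{ij}-x_ix_j=\sigma^2\langle B1_{\mathcal C_i},1_{\mathcal C_j}\rangle$. Given that $\mathcal C$ is a block, the other blocks are the components of $G_{1-\delta}[V\setminus\mathcal C]$. Two applications of Lemma 5 bound the expectation by
$$C\sigma^4\delta^{-1}\,\mathbb E\sum_i\|B1_{\mathcal C_i}\|^2\le C\sigma^4\delta^{-3/2}\le C\sigma.\qquad∎$$

**Theorem 15.** *For fixed $\Lambda\ge1$, the vector $(x_i)$ converges in law in $\ell^2$ to the Aldous–Limic limit with parameters $(\theta,\Lambda)$.*

*Proof.* In this proof, $x$ and $M$ refer to the blocks at the earlier level $\Lambda_n=\log(1/\sigma)$. By Lemma 13, $1/s_2=\Lambda_n+o_{\mathbb P}(1)$. Moreover, in probability, $s_3/s_2^3\to1$ and $s_k/s_2^k\to\sum\theta_i^k$ for $k\ge4$. Convergence of these power sums implies $x_i/s_2\to\theta_i$.

Put $q=\Lambda_n-\Lambda$. Between the two levels, blocks $i$ and $j$ receive a Poisson number of edges of mean $qM_{ij}$. The theorem of Aldous and Limic applies to the graph with means $qx_ix_j$. Couple the two graphs monotonically on each pair. Let $E_{ij}=|M_{ij}-x_ix_j|1_{i\ne j}$, and let $W$ be the matrix of means of their union. By Lemma 14,
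$$\|W\|\le qs_2+q\|E\|_{HS}=1-\frac{\Lambda+o_{\mathbb P}(1)}{\Lambda_n}.$$
Two blocks connected in the union but not in the intersection are joined by a path using an edge of the difference. The sums of squared component masses in the union and in the intersection therefore differ, in conditional mean, by at most
$$\big\langle x,(I-W)^{-1}qE\,(I-W)^{-1}x\big\rangle=O_{\mathbb P}(\Lambda_n^2\sqrt\sigma)\to0 .$$
For nested graphs, the difference of these sums bounds the squared $\ell^2$ distance between the ordered mass vectors [5, Lemma 17]. ∎

### 5.2 The distances between sampled vertices

Fix $\Lambda\ge\lambda\ge1$ and put $t=1+\lambda\sigma^2$. An edge of $G_t$ is *late* if its capacity exceeds $1-\delta$. A block is *small* if $x_i\le a$, and *large* otherwise. The *mass* of a tuple $(z_i)$ is $\prod_i\sigma\varphi_{z_i}$. Let $Y$ be the maximum of $\sigma\varphi(\mathcal C)$ over the components of $G_t$. It is tight by Lemma 7(a).

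**Lemma 16.** *Let $n\to\infty$ and then $a\to0$, and put $r_\Lambda=C\Lambda^{-1}\log(2\Lambda)$.*

*(a) With probability at least $1-C\Lambda^{-2}-o(1)$, every block has tree diameter at most $r_\Lambda\sigma^{-2}$, and every tree path in $G_t$ longer than $r_\Lambda\sigma^{-2}$ meets a large block.*

*(b) The total mass of the pairs connected in $G_t$ whose tree path meets a small block tends to $0$ in probability.*

*Proof.* Take $\ell=\ell_\delta$ and $q=q_\ell$ from Lemma 6. An *exit* of a block $\mathcal C$ is one of the following:

- a vertex $z\in\mathcal C$, with value $\sigma\varphi_z$;
- a late edge leaving $\mathcal C$, together with a path of length less than $\ell$ in $G_t[V\setminus\mathcal C]$ from its outer end to a vertex $z$, with value $\sigma\varphi_z$;
- a late edge leaving $\mathcal C$ whose outer end starts some path of length $\ell$ in $G_t[V\setminus\mathcal C]$, with value $1$.

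Let $\Xi$ be the sum, over small blocks and over pairs of exits occurring edge-disjointly, of the product of the two values. Put
$$f=\sigma\varphi+(\Lambda+\lambda)\sigma^2\Big(\sigma\sum_{j<\ell}t^j\varphi+q\Big),$$
so that $\|f\|\le C_\Lambda\sigma$. Given that $\mathcal C$ is a block, the late edges and the edges outside $\mathcal C$ are unconditioned. The BK inequality therefore gives
$$\mathbb E\Xi\le\mathbb E\sum_{\mathcal C\text{ small}}\langle f,A1_{\mathcal C}\rangle^2\le C_\Lambda\Big(\mathbb E\sum_ix_i^21_{x_i\le a}+\sigma^2\,\mathbb E\sum_i\|B1_{\mathcal C_i}\|^2\Big).$$
The first term tends to $0$ by Theorem 15 and the second moment bound in Lemma 13. The second tends to $0$ by Lemma 5.

A tree path meets each block in a subpath. If $\Xi<1$, no tree path crosses a small block and continues for more than $\ell$ edges on both sides. Lemma 7(b) bounds the diameters of the blocks. Considering the block at the middle of a long path proves (a). The mass in (b) is at most $(1+Y)^2\Xi$. ∎

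The number of large blocks is tight. Assign each vertex of a component to a nearest large block, if the component contains one. Since $\Lambda$ is arbitrary, Lemma 16(a) has the following consequence.

**Fact 17.** *For fixed $\lambda$ and $r,\rho>0$, there are $m$ and $a'>0$ such that, for large $n$, the following holds with probability at least $1-\rho$. Every component of $G_t$ splits into at most $m$ sets, each of tree diameter at most $r\sigma^{-2}$ and carrying a fraction at least $a'$ of its weight.*

In particular, since each component is connected, the largest tree diameter is $O_{\mathbb P}(\sigma^{-2})$.

For $k\ge2$, choose $(z_1,\dots,z_k)$ among the tuples lying in a single component of $G_t$, with probability proportional to mass.

**Theorem 18.** *The matrix $(\sigma^2d(z_i,z_j))_{i,j\le k}$ converges in law. The limit depends only on $(\theta,\lambda,k)$.*

*Proof.* The total mass of the admissible tuples is bounded away from zero in probability, by Theorem 15 with $\Lambda=1$. As $Y$ is tight, a set of pairs of vanishing mass contains some $(z_i,z_j)$, $i\ne j$, with vanishing probability.

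*Counting late edges.* The expected total mass of the endpoint pairs of paths of length $j$ in $G_t$ is at most $\sigma^2t^j$. Given $G_t$, edges are late independently with probability $(\Lambda+\lambda)\sigma^2/t$. Fix $K\ge1$ and $\eta>0$. Consider the paths of length $j\le K\sigma^{-2}$ for which
$$\left|\frac{\#\{\text{late edges}\}}{\Lambda+\lambda}-\sigma^2j\right|>\eta.$$
By Chebyshev's inequality, their expected total mass is at most $CK^2e^{\lambda K}/(\eta^2\Lambda)$ for large $n$. Tree diameters are $O_{\mathbb P}(\sigma^{-2})$. So, as $n\to\infty$ and then $\Lambda\to\infty$, we may replace $\sigma^2d(z_i,z_j)$ by the number of late edges on the tree path divided by $\Lambda+\lambda$.

*Keeping finitely many blocks.* Fix $\Lambda$. Form the graph whose vertices are the $N$ heaviest blocks and whose edges are the late edges between them. Take its minimum spanning forest.

If the tree paths joining a tuple stay in these blocks, then their late edges belong to this forest. By Lemma 16(b), the other admissible tuples have vanishing mass as $n\to\infty$ and then $N\to\infty$. We may therefore sample the tuple, and count late edges, in the finite forest.

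Given the blocks, the finite graph is generated by Poisson processes of rates $(M_{ij})_{i<j\le N}$ run for time $\Lambda+\lambda$. The sampling weights are $(x_i)_{i\le N}$. By Lemma 14 and Theorem 15, these parameters converge jointly in law to limits depending only on $(\theta,\Lambda)$. The law of the sampled distances is continuous in the parameters when $x_1>0$. Thus each approximation converges, and the theorem follows. ∎

## 6 Proofs of the main theorems

**Proof of Theorem 1.** Fix $r>0$. Apply Theorem 9(b) and Fact 17 at one sufficiently large value of $\lambda$. They give an $m$ such that, with probability at least $1-r$, the space $\sigma^2T_n$ is covered by $m$ sets of diameter at most $r$.

Now take a new $\lambda$ for which Theorem 9 holds with $\rho=r/m$. Partition $\mathcal G$ into as few sets of rescaled diameter at most $r$ as possible, by a rule depending only on its tree. On the events above there are at most $m$ sets. Apply Theorem 9(c) to each of them. With probability at least $1-Cr$, the space $\sigma^2T_n$ is then within GHP distance $Cr$ of
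$$(\mathcal G,\ \sigma^2d,\ \varphi/\varphi(\mathcal G)).$$

By Fact 17 and the law of large numbers, for large $k$ this space is in turn within $Cr$ of the space formed by $k$ independent samples with their empirical measure, with probability at least $1-Cr$. The tuple of Theorem 18 picks a component with probability proportional to $\varphi(\mathcal C)^k$, and then samples independently in it. By Theorem 9(a), it picks $\mathcal G$ with probability at least $1-2r$.

So for every $r$, the law of $\sigma^2T_n$ is eventually within Prokhorov distance $Cr$ of a convergent sequence whose limit depends only on $(\theta,\lambda,k)$. The GHP space is complete and separable, so $\sigma^2T_n$ converges in law. Two sequences with the same $\theta$ can be treated with the same $\lambda$ and $k$, so they have the same limit. As a limit of trees with vanishing edge lengths, it is a real tree.

It remains to exclude atoms. Fix $\rho$ and a corresponding $\lambda$ in Theorem 9. Delete each edge of the tree on $\mathcal G$ independently with probability $\sigma^2/\sqrt r$. Let $S$ contain each resulting piece independently with probability $1/2$.

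The pairs at rescaled distance at most $r'$ in $G_{1+\lambda\sigma^2}$ have expected mass at most $(r'+\sigma^2)e^{\lambda r'}$, while $\sigma\varphi(\mathcal G)\ge c_1$. Two vertices of $\mathcal G$ sampled by weight therefore lie in the same piece with vanishing probability, as $n\to\infty$ and then $r\to0$. Hence $\varphi(S)/\varphi(\mathcal G)\to1/2$.

Theorem 9(c) then gives $\mathbb E(|\hat S|/|T_n|-1/2)^2\le C\rho$ for small $r$. The left side is a quarter of the probability that two uniform vertices $U,U'$ of $T_n$ project to the same piece. Projection onto $\mathcal G$ does not increase distances, so
$$\limsup_n\mathbb P(\sigma^2d(U,U')\le r)\le C\rho+\sqrt r .$$
Two independent points of the limit are thus almost surely distinct. ∎

**Proof of Theorem 2.** For $a_{xy}=1/n$ we have $\sigma^2=n^{-1/3}$ and $\theta=0$. So $\mathscr M^0=\mathscr M$ by [1].

Let $\theta_1>0$ and $\bar t_n=\infty$. Let $\Lambda_n\to\infty$ arbitrarily slowly, and put $\delta=\Lambda_n\sigma^2$. By Lemma 13,
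$$\Sigma_4\ge(\theta_1^4-o_{\mathbb P}(1))\,\sigma^4\delta^{-4}.$$
By the proof of that lemma, the quadruples whose spanning subtree is not a star contribute $o_{\mathbb P}(\sigma^4\delta^{-4})$. Stars with a leg shorter than $\ell=1/(\delta\Lambda_n)$ contribute at most $4\lceil\ell\rceil\sigma^4\delta^{-3}=o(\sigma^4\delta^{-4})$ in mean.

With high probability, $\sigma^2T_n$ therefore contains a star with four legs of length at least $\Lambda_n^{-2}$. As $\Lambda_n$ grows arbitrarily slowly, the largest such length is bounded away from zero in probability.

Having four points at mutual distance $2r$ is a closed property for the Gromov–Hausdorff topology. So $\mathscr M^\theta$ almost surely has a point of degree at least $4$, whereas $\mathscr M$ is almost surely binary [1]. The last assertion follows by taking subsequences. ∎

**Proof of Corollary 3.** If $\sigma^3\le C/\sqrt n$, then concavity and $\psi(\sqrt n)\ge3/8$ give $\psi(v)\asymp v/\sqrt n$ for $v\le\sqrt n$. So (iv) holds in this case.

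(a) Here $A=\varphi\varphi^T$ with $\varphi=w/\|w\|$. Conditions (i)–(iv) are immediate. Condition (v) follows from $\varphi(S)\le\sqrt{|S|}$ and $\varphi(V)\ge c\sqrt n$. Uniform integrability of $w_X^3$ gives $\theta=0$, and $n^{1/3}\sigma^2\to\mathbb E[W^3]^{2/3}/\mathbb E[W^2]$.

(b) In the additive case, $A$ has only one positive eigenvalue, with eigenvector $w/\|w\|+1_V/\sqrt n$. In the other case $\varphi_x\asymp w_x/\|w\|$, and the Markov kernel $a_{xy}\varphi_y/\varphi_x$ is at least $c\varphi_y^2$, which gives the gap.

In both cases $\sqrt n\varphi_x\asymp w_x$ and $nb_x\le Cw_x^2$. This gives (i) and (iii), and (v) follows as in (a). For $u\le1$, direct summation gives
$$\psi(u\sqrt n)\asymp\begin{cases}\min\big(u\,n^{(4-\tau)/(\tau-1)},\,u^{\tau-3}\big),&\tau<4,\\ u\log\big(2\min(n,1/u)\big),&\tau=4.\end{cases}$$
So (iv) holds. The orders of $\sigma$ and $\max_x\varphi_x/\sigma$ follow from that of $\sum_xw_x^3$.

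(c) The kernels converge in Hilbert–Schmidt norm. By irreducibility, the leading eigenvalue of the limit is simple and $f>0$ almost everywhere. This gives (i)–(iii), and $\sqrt n\varphi\to f$ in $L^2$. The operators also converge as maps from $L^2$ to $L^3$, so $\sqrt n\varphi\to f$ in $L^3$. Hence (iv) holds, $\theta=0$, and $n^{1/3}\sigma^2\to\|f\|_3^2$.

(d) We argue as in [15]. Only the order of the capacities matters, so take them uniform on $[0,\bar t_n]$. For each pair, the two laws on $[0,\bar t_n]\cup\{\text{absent}\}$ are at squared Hellinger distance $O(a_{xy}^3)$. Since $\sum a_{xy}^3\le b(V)\max_x\sqrt{b_x}\to0$, the total variation distance between the two models tends to zero. ∎
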